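\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}

\newcommand{\sF}{\mathscr{F}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\sQ}{\mathscr{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Be}{\mathrm{B}}
\newcommand{\proet}{\mathrm{pro\acute{e}t}}
\newcommand{\limone}{\varprojlim\nolimits^{1}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\coker}{coker}

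\begin{document}

\title{Artin vanishing on rigid analytic Stein spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the algebraically closed nonarchimedean fields $C$ and the integers $n$ for which Zariski-constructible sheaves of $\bZ/n\bZ$-modules on Stein spaces over $C$ have no cohomology above the dimension. The only exception occurs when $C$ has mixed characteristic $(0,p)$, $p$ divides $n$, and $C$ is not spherically complete. Away from $p$-torsion in mixed characteristic, we prove vanishing on all affinoid and quasi-Stein spaces for every torsion sheaf which is locally constant along a Zariski stratification, with no finiteness condition on its stalks or monodromy. The main tools are a local-to-global principle for the cohomology of Runge pairs, and a theorem asserting that over a spherically complete field the mod $p$ cohomology of a Stein space is the inverse limit of that of its affinoids.
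\end{abstract}

\tableofcontents

\section{Introduction}

A complex Stein manifold of dimension $d$ has no cohomology in degrees above $d$, whatever local system one takes as coefficients. This is a consequence of the Morse theory of Andreotti and Frankel \cite{AF}. In this paper we ask how much of this statement survives over a complete algebraically closed nonarchimedean field $C$.

For affinoids, Hansen \cite[Conjecture 1.2]{Han} conjectured that Zariski-constructible sheaves of $\bZ/n\bZ$-modules, with $n$ invertible in $\cO_C$, have no \'etale cohomology above the dimension. Following work of Berkovich on algebraizable situations, he proved this when $C$ has characteristic zero and the space and the sheaf descend to a discretely valued field \cite[Theorem 1.3]{Han}. The descent hypothesis was removed by Bhatt and Mathew \cite[Theorem 7.3]{BM}. The strongest result in the literature is the following.

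\begin{thm}[Gabber--Zavyalov, {\cite[Theorem 4.4]{GZ}}]\label{GZ}
Let $X=\mathrm{Spa}\,A$ be an affinoid over $C$, and let $\sF$ be the pullback of a torsion \'etale sheaf on $\Spec A$. Then $H^i(X,\sF)=0$ for $i>\dim X$. For every $n\geq1$, this applies to finite locally constant sheaves of $\bZ/n\bZ$-modules, and to Zariski-constructible ones if $C$ has characteristic zero.
\end{thm}

For non-algebraic sheaves in positive characteristic, \cite{GZ} also establishes Hansen's conjecture in degree $2\dim X$. In characteristic zero and for $n$ invertible in $\cO_C$, vanishing passes from affinoids to their increasing unions \cite[\S3.4]{Han}, \cite[\S4]{Zhou}.

Finiteness enters these results twice. First, the sheaves are built from local systems with finite monodromy. This excludes, for example, the local system with stalk $\bF_\ell[t^{\pm1}]$ and monodromy $t$ around a loop in the skeleton of an affinoid curve. Second, the passage to Stein spaces uses that affinoids have finite cohomology groups. This is false for $p$-torsion coefficients, already for the closed disc. Our aim is to do without both kinds of finiteness.

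\begin{defn}
An abelian \'etale sheaf on a rigid space $X$ is \emph{weakly Zariski-constructible} if it is locally constant along the strata of some locally finite partition of $X$ into Zariski locally closed subsets. No condition is imposed on the stalks.

The space $X$ is \emph{quasi-Stein} if it is a union of affinoid opens $U_1\subset U_2\subset\cdots$, each a Weierstrass domain in the next. It is \emph{Stein} if one can also arrange that each $U_n$ is relatively compact in $U_{n+1}$.
\end{defn}

Thus a sheaf of $\bZ/n\bZ$-modules is Zariski-constructible when it is weakly Zariski-constructible and has finite stalks. Every affinoid is quasi-Stein. Here is our main result.

\begin{thm}\label{main}
Let $X$ be a quasi-Stein space of dimension $d$ over $C$, and let $\sF$ be a weakly Zariski-constructible torsion sheaf on $X$. Then $H^i(X,\sF)=0$ for $i>d+1$. Moreover,
\[
H^i(X,\sF)=0\qquad\text{for all }i>d
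\]
in each of the following cases.

\emph{i.} $C$ has equal characteristic, or $C$ has mixed characteristic $(0,p)$ and $\sF$ has no $p$-torsion.

\emph{ii.} $C$ has mixed characteristic and is spherically complete, $X$ is Stein, and $\sF$ is a Zariski-constructible sheaf of $\bZ/n\bZ$-modules for an arbitrary $n\geq1$.
\end{thm}

Hansen's conjecture is contained in the special case of part i where $X$ is affinoid and the stalks are finite. In part ii, none of the three hypotheses on $C$, $\sF$ and $X$ can be dropped.

\begin{thm}\label{sharp}
Suppose that $C$ has mixed characteristic $(0,p)$.

\emph{i.} If $C$ is not spherically complete, then for every $d\geq1$ there is a smooth Stein space $X$ of dimension $d$ with $H^{d+1}(X,\bF_p)\neq0$.

\emph{ii.} The open unit disc $D$ satisfies $H^2(D,\bigoplus_{\bN}\bF_p)\neq0$.

\emph{iii.} The smooth quasi-Stein surface $X=\{|p|\leq|S|<1,\ |T|\leq1\}$ satisfies $H^3(X,\bF_p)\neq0$.
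\end{thm}

Together, the two theorems settle the question for Zariski-constructible sheaves on Stein spaces.

\begin{cor}
Fix $C$ and integers $n,d\geq1$. There is a Zariski-constructible sheaf of $\bZ/n\bZ$-modules on a $d$-dimensional Stein space over $C$ with nonzero cohomology in some degree above $d$ if and only if $C$ has mixed characteristic $(0,p)$, $p$ divides $n$, and $C$ is not spherically complete.
\end{cor}

The relevance of spherical completeness was observed by Colmez, Dospinescu and Nizio{\l}: for the open unit disc, $H^2_{\mathrm{\acute{e}t}}(D,\bQ_p)$ vanishes exactly when $C$ is spherically complete, cf.\ \cite[Remark 2.9]{CN}. Theorem \ref{sharp}.i is a mod $p$ variant of their example.

We now describe the two main ingredients. A weakly Zariski-constructible sheaf can be approximated by finite ones only locally on its strata, whereas Artin vanishing is a global statement. The remedy is to prove more. Andreotti and Narasimhan \cite{AN} extended the Andreotti--Frankel theorem to Runge pairs, which suggests the next definition.

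\begin{defn}
An overconvergent abelian \'etale sheaf $\sF$ on an affinoid $X$ is \emph{$m$-Runge} if, for every affinoid open $V\subset X$ and every $h\in\cO(V)$, the relative cohomology groups $H^i(V,V(|h|\leq1);\sF)$ vanish for $i>m$.
\end{defn}

Taking for $h$ a large constant shows that this implies $H^i(X,\sF)=0$ for $i>m$. The advantage of the stronger condition is that it can be checked locally.

\begin{thm}\label{local}
Let $\sF$ be an overconvergent abelian \'etale sheaf on an affinoid $X$. If every point of the Berkovich space of $X$ has an affinoid neighborhood on which $\sF$ is $m$-Runge, then $\sF$ is $m$-Runge.
\end{thm}

The proof is an elementary nonarchimedean version of the bump method of Andreotti and Grauert \cite{AG}. It reduces Theorem \ref{main}.i to finite local systems on smooth affinoids. There we can use Elkik's algebraization theorem and the relative Artin vanishing theorem of Hansen and Scholze \cite{HS}.

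In mixed characteristic, the sheaf $\bF_p$ on the closed disc is not $1$-Runge, and the cohomology groups of an exhaustion of a Stein space need not satisfy the Mittag-Leffler condition. The following theorem takes the place of the finiteness assertion in Hansen's theorem.

\begin{thm}\label{limit}
Suppose that $C$ is spherically complete of mixed characteristic $(0,p)$. Let $X$ be a union of affinoid opens $U_1\Subset U_2\Subset\cdots$, and let $\sF$ be a Zariski-constructible sheaf of $\bF_p$-modules on $X$. Then for every $i$ we have
\[
\limone H^i(U_n,\sF)=0\qquad\text{and}\qquad H^i(X,\sF)=\varprojlim H^i(U_n,\sF).
\]
\end{thm}

Here we start from the almost finiteness of $\cO^+/p$-cohomology, due to Scholze \cite{Sch} and, in the generality we need, to Zavyalov \cite{Zav}. Shao \cite[\S3]{Shao} has recently used this kind of finiteness to study the almost vanishing of $\limone$ for integral structure sheaves on smooth partially proper spaces. For \'etale cohomology there is a further difficulty, since the Artin--Schreier operator is not linear and does not respect almost isomorphisms. We overcome it by constructing a generalized limit for sequences in $\cO_{C^\flat}$ which commutes with Frobenius.

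One case is not decided by our results.

\begin{question}
Let $X$ be an affinoid of dimension $d$ in mixed characteristic $(0,p)$, and let $\sF$ be a weakly Zariski-constructible sheaf of $\bF_p$-modules with infinite stalks. Is $H^{d+1}(X,\sF)=0$?
\end{question}

\subsubsection*{Remarks on terminology and conventions.}

Throughout, $C$ is algebraically closed and complete for a nontrivial nonarchimedean absolute value. Rigid spaces are adic spaces locally of finite type over $C$, and cohomology is \'etale cohomology unless indicated otherwise. The Berkovich space of an affinoid $V$ is written $V^\Be$. An affinoid neighborhood of $x\in V^\Be$ is an affinoid open $V'\subset V$ such that $x$ is interior to $V'^\Be$.

A Weierstrass domain in $V$ is a subset $V(|h_1|\leq1,\dots,|h_r|\leq1)$ with $h_j\in\cO(V)$. These are the affinoid opens $W$ for which $\cO(V)\to\cO(W)$ has dense image \cite[\S7.3.4]{BGR}, so our quasi-Stein spaces are those of Kiehl. For an affinoid open $U$ of an affinoid $U'$, we write $U\Subset U'$ if some closed immersion of $U'$ into a closed unit polydisc $\bB^r$ carries $U$ into a concentric polydisc of radius less than one.

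For a torsion sheaf $\sF$, we set $\delta(\sF)=1$ if $C$ has mixed characteristic $(0,p)$ and $\sF$ has nonzero $p$-torsion, and $\delta(\sF)=0$ otherwise. This number does not increase under pullback or passage to subquotients. Finally, $M^{(I)}$ denotes a direct sum of copies of $M$ indexed by $I$.

\section{Preliminaries}

\subsection{Weakly Zariski-constructible sheaves}

Specializations in a rigid space do not leave a Zariski locally closed subset, so weakly Zariski-constructible sheaves are overconvergent. On an affinoid $V$, overconvergent sheaves are equivalent to \'etale sheaves on $V^\Be$, compatibly with cohomology \cite[Theorem 8.3.5]{Hub}. We use this identification freely.

For an affinoid open $W\subset V$, let $H^i(V,W;\sF)$ be the cohomology of the fiber of $R\Gamma(V,\sF)\to R\Gamma(W,\sF)$. If $V=V'\cup W$ with $V'$ affinoid, the Mayer--Vietoris sequence gives the excision isomorphism
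\begin{equation}\label{excision}
H^i(V,W;\sF)=H^i(V',V'\cap W;\sF).
\end{equation}
For overconvergent $\sF$ we also have
\begin{equation}\label{compact}
H^i(V,W;\sF)=H^i_c(V^\Be\smallsetminus W^\Be,\sF).
\end{equation}
Here $H^i_c$ is Berkovich's cohomology with compact support, which turns directed unions of open subsets into colimits; see \cite[\S\S4.3, 5.2]{Ber}. Lastly, if $X$ is an increasing union of affinoid opens $U_n$, then \cite[Lemma 3.9.2]{Hub} gives an exact sequence
\begin{equation}\label{milnor}
0\to\limone H^{i-1}(U_n,\sF)\to H^i(X,\sF)\to\varprojlim H^i(U_n,\sF)\to0.
\end{equation}

\begin{lem}\label{formal}
The $m$-Runge sheaves are stable under extensions, filtered colimits, and pushforward along closed immersions of affinoids. If $\sF$ is $m$-Runge on $X$ and $W\subset X$ is a Weierstrass domain, then $H^m(X,\sF)\to H^m(W,\sF)$ is surjective.
\end{lem}

\begin{proof}
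For colimits, use that affinoids are quasicompact and quasiseparated \cite[Lemma 2.3.13]{Hub}. The other two stabilities are immediate from the definition. Imposing the inequalities defining $W$ one at a time writes the restriction map as a composite of surjections.
\end{proof}

\begin{lem}\label{indfinite}
Let $\sF$ be a locally constant torsion sheaf on an affinoid $X$. Every $x\in X^\Be$ has an affinoid neighborhood on which $\sF$ is a filtered union of finite locally constant sheaves.
\end{lem}

\begin{proof}
Let $M$ be the stalk of $\sF$ at a geometric point over $x$. Since rigid spaces are locally connected, $\mathscr{H}\!om(\underline{M},\sF)$ is locally constant, hence overconvergent, with stalk $\mathrm{Hom}(M,M)$ at this point. The identity of $M$ therefore extends to a map $\underline{M}\to\sF$ over an \'etale neighborhood in Berkovich's sense. Berkovich's \'etale maps are locally finite, so we may assume that this map is defined on a connected finite \'etale Galois cover $V'$ of a connected affinoid neighborhood $V$ of $x$. It is an isomorphism at one point, and hence on all of $V'$. Thus $\sF|_V$ comes from an action of the finite group $\mathrm{Gal}(V'/V)$ on the torsion group $M$, and $M$ is the union of its finite stable subgroups.
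\end{proof}

\subsection{Runge pairs and small caps}

In this section we prove Theorem \ref{local}. Fix an affinoid $V$, a function $h\in\cO(V)$, and an open cover $\mathcal{U}$ of the compact space $V^\Be$. Put $W=V(|h|\leq1)$.

\begin{defn}
A Weierstrass domain $W'\subset V$ is \emph{accessible} if there is a chain
\[
V=W_0\supset W_1\supset\cdots\supset W_s=W',\qquad W_k=W_{k-1}(|u_k|\leq1),
\]
where each $u_k\in\cO(V)$ satisfies $|u_k|\leq1$ on $W$, and where the Berkovich space of each \emph{cap} $V_k=W_{k-1}(|u_k|\geq1)$ lies in a member of $\mathcal{U}$.
\end{defn}

\begin{prop}\label{caps}
The accessible domains are stable under finite intersections, and the intersection of their Berkovich spaces is $W^\Be$. If $W$ is empty, then the empty domain is accessible.
\end{prop}

\begin{proof}
Given two chains, concatenate their lists of functions. Each new cap is contained in an old one, which proves the first assertion. The third follows from the first two by compactness.

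Let $K\supset W^\Be$ be the intersection in question, and suppose that $K\neq W^\Be$. Call $u\in\cO(V)$ a \emph{cutting function} if $|u|\leq1$ on $W$ and $\max_K|u|>1$, and then put
\[
P(u)=\{x\in K: |u(x)|\geq1\}.
\]
By our supposition, $h$ is a cutting function.

\emph{Claim. Given a cutting function $u$, a function $g\in\cO(V)$ and $\varepsilon>0$, there is a cutting function $u'$ such that $P(u')\subset P(u)$ and $|g|$ varies by at most $2\varepsilon$ on $P(u')$.}

Let $M=\max_K|u|$, and let $\mu$ be the maximum of $|g|$ on $\{x\in K:|u(x)|=M\}$. By compactness there is $M'\in|C^\times|$ with $1<M'<M$ such that
\begin{equation}\label{upper}
|g(x)|<\mu+\varepsilon\qquad\text{whenever }x\in K\text{ and }|u(x)|\geq M'.
\end{equation}
If $\mu=0$, take $u'=u/c$ with $|c|=M'$. If $\mu>0$, choose in turn a real number $\mu'$, an integer $N\geq1$ and an element $c\in C$ with
\[
\max(0,\mu-\varepsilon)<\mu'<\mu,\qquad (M'/M)^N\max_{V^\Be}|g|<\mu',\qquad M^N\mu'\leq|c|<M^N\mu,
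\]
and put $u'=u^Ng/c$. Then $|u'|<1$ wherever $|u|\leq M'$, in particular on $W$. At a point of $K$ with $|u|=M$ and $|g|=\mu$ we have $|u'|>1$. So $u'$ is a cutting function, and $M'<|u|\leq M$ on $P(u')$. On $P(u')$ we therefore have $|g|<\mu+\varepsilon$ by \eqref{upper}, and $|g|\geq|c|/M^N>\mu-\varepsilon$. This proves the claim.

The topology of the compact space $V^\Be$ is generated by the functions $|g|$. By the Lebesgue covering lemma, there are $g_1,\dots,g_r$ and $\varepsilon>0$ such that any subset on which every $|g_j|$ varies by at most $2\varepsilon$ lies in a member of $\mathcal{U}$. Applying the claim $r$ times, we find a cutting function $u$ and a member $U\in\mathcal{U}$ with $P(u)\subset U$.

Now $P(u)$ is the directed intersection of the compact sets $W'(|u|\geq1)^\Be$ for accessible $W'$, so one of these sets lies in $U$. For that $W'$, the domain $W'(|u|\leq1)$ is accessible. Its Berkovich space does not contain $K$, which is a contradiction.
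\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Let $V\subset X$ be an affinoid open, let $h\in\cO(V)$, and put $W=V(|h|\leq1)$. Let $\mathcal{U}$ be the cover of $V^\Be$ induced by the interiors of the given neighborhoods. For any chain as above, $\sF$ is $m$-Runge on each cap $V_k$. Since $W_{k-1}=V_k\cup W_k$, excision gives
\[
H^i(W_{k-1},W_k;\sF)=H^i(V_k,V_k(|u_k|\leq1);\sF)=0\qquad(i>m).
\]
Hence $H^i(V,W';\sF)=0$ for every accessible $W'$ and every $i>m$. By Proposition \ref{caps}, $V^\Be\smallsetminus W^\Be$ is the directed union of the open sets $V^\Be\smallsetminus W'^\Be$. We conclude by \eqref{compact}.
\end{proof}

\subsection{Frobenius modules over a spherically complete field}\label{secfrob}

In this section $E$ is a spherically complete, algebraically closed nonarchimedean field of characteristic $p$. We write $O$ for its valuation ring and $\fm$ for the maximal ideal, and we fix $0\neq\varpi\in\fm$. An $O$-module $M$ is almost zero if $\fm M=0$. It is almost finitely generated if for each $a\in\fm$ some finitely generated submodule of $M$ contains $aM$.

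For an abelian group $M$, let
\[
M^*=M^{\bN}/M^{(\bN)}
\]
be the group of sequences modulo eventually zero sequences. This is an exact functor of $M$, and constant sequences give a natural map $M\to M^*$. The ring $O^*$ is a perfect $O$-algebra. It is torsion-free, and hence flat, over $O$.

\begin{lem}\label{sum}
For any tower $(H_n)$ of abelian groups, the map $\limone H_n\to\limone H_n^*$ is zero.
\end{lem}

\begin{proof}
Write $t_{r,n}:H_r\to H_n$ for the transition maps. Given $(x_n)\in\prod H_n$, let $y_n\in H_n^*$ be the class of the sequence $j\mapsto\sum_{n\leq r\leq j}t_{r,n}(x_r)$. Then $y_n-t_{n+1,n}(y_{n+1})=x_n$ in $H_n^*$.
\end{proof}

\begin{lem}\label{almostfg}
If $M$ is an almost finitely generated $O$-module, the natural map $\mu_M:M\otimes_OO^*\to M^*$ has almost zero kernel and cokernel.
\end{lem}

\begin{proof}
Call $M$ good if the conclusion holds. The kernel and cokernel of $\mu_M$ are $O$-linear functors of $M$. As $\fm^2=\fm$, it follows that $M$ is good provided that, for each $a\in\fm$, multiplication by $a$ on $M$ factors through a good module. Principal ideals are good. For any ideal $J$ and any $a\in\fm$ there is a principal ideal between $aJ$ and $J$, so all ideals are good. The source and target of $\mu_M$ are exact in $M$, so cyclic modules are good, and then so are finitely generated modules. A second use of the factorization criterion finishes the proof.
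\end{proof}

The next lemma is the only place where spherical completeness is used. Without the condition on Frobenius, it is the classical algebraic compactness of maximal valuation rings, cf.\ \cite{War}, and our proof follows the pattern of that theory.

\begin{lem}\label{retraction}
There is an $O$-linear map $\rho:O^*\to O$ with $\rho(1)=1$ and $\rho(x^p)=\rho(x)^p$ for all $x\in O^*$.
\end{lem}

\begin{proof}
By a ball we mean an open ball, a closed ball, a point, or $E$ itself. We begin with two observations.

(a) \emph{A coset of an additive subgroup of $E$ which is definable with parameters in the valued field $E$ is a finite union of balls.} By quantifier elimination, every definable subset of $E$ is a finite union of sets $B'=B\smallsetminus(B_1\cup\dots\cup B_r)$, where $B$ is a ball and the $B_j$ are proper subballs \cite{Hol}. It suffices to show that a coset containing $B'$ contains every $b\in B$. No ball is a finite union of proper subballs, because the residue field is infinite and the value group is dense. So we can pick $x\in B'$, and then $y\in B'$ such that $z=y+b-x$ also lies in $B'$. Then $b=x-y+z$ lies in the coset.

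(b) \emph{If a family of subsets of $O$ has the finite intersection property, and each member is a finite union of balls, then its intersection is nonempty.} Extend the family to an ultrafilter. Each member contains a ball belonging to the ultrafilter. These balls meet pairwise, so they form a chain, and they have a common point by spherical completeness.

Now consider the following system of equations in unknowns $z_x\in O$, indexed by $x\in O^*$:
\[
z_1=1,\qquad z_{x+y}=z_x+z_y,\qquad z_{ax}=az_x\quad(a\in O),\qquad z_{x^p}=z_x^p.
\]
Every finite subsystem has a solution: represent the finitely many indices involved by sequences, and take their $j$th terms for large $j$. By Zorn's lemma, we can add equations of the form $z_x=c$, with $c\in O$, to obtain a system $\Sigma$ which is maximal subject to all its finite subsystems being solvable.

Fix $x$. For a finite subsystem $\Sigma_0\subset\Sigma$, let $S(\Sigma_0)\subset O$ be the set of values of $z_x$ in solutions of $\Sigma_0$. This set is nonempty and definable. It is a coset of a subgroup, since every equation sets an additive polynomial equal to a constant. The sets $S(\Sigma_0)$ have the finite intersection property, so by (a) and (b) they have a common element $c$. By maximality, the equation $z_x=c$ belongs to $\Sigma$. Put $\rho(x)=c$. Each of the original equations involves only finitely many unknowns, so it is satisfied by these values.
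\end{proof}

A \emph{$\varphi$-complex} is a complex $K$ of $O$-modules with an additive automorphism $\varphi$ such that $\varphi(ax)=a^p\varphi(x)$ for $a\in O$. We write $K/a$ for the cone of multiplication by $a$, and $K^\varphi$ for the fiber of $\varphi-1$. Let $\overline{K}$ be the cone of $\fm\otimes_OK\to E\otimes_OK$. It is a $\varphi$-complex representing $K\otimes^L_OE/\fm$, and there is a natural map $K\to\overline{K}$. Put
\[
\Phi(K)=\overline{K}^{\,\varphi}.
\]

\begin{prop}\label{tower}
Let $(K_n)$ be a tower of $\varphi$-complexes. Suppose that for all $i$ and $n$ the image of $H^i(K_{n+1}/\varpi)\to H^i(K_n/\varpi)$ is almost finitely generated. Then for all $i$ the natural map
\[
\limone H^i(K_n^\varphi)\to\limone H^i(\Phi(K_n))
\]
is zero.
\end{prop}

\begin{proof}
The map $K_n\to K_n^*$ factors, compatibly in $n$, into maps of $\varphi$-complexes
\[
K_n\xrightarrow{\ \iota\ }K_n\otimes_OO^*\xrightarrow{\ \mu\ }K_n^*.
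\]

\textbf{Step One.} \emph{The map $\mu$ induces an isomorphism on $\limone H^i(\Phi(-))$.}

Let $N_n$ be the cone of $\mu$, and put $M_n^i=H^i(K_n/\varpi)$. On cohomology modulo $\varpi$, the map $\mu$ induces $M_n^i\otimes_OO^*\to(M_n^i)^*$. By the hypothesis and Lemma \ref{almostfg}, the transition maps on the kernels and on the cokernels of these maps factor through almost zero modules. Hence
\[
H^i(N_{n+2}/\varpi)\to H^i(N_n/\varpi)
\]
has almost zero image. Applying $\varphi^k$, we see that the same holds with $\varpi^{p^k}$ in place of $\varpi$, for every $k\geq0$. A map with almost zero image becomes zero after tensoring with $\fm$. Since $\fm$ is flat and $E/\fm$ is the union of the modules $\varpi^{-p^k}\fm/\fm\cong\fm\otimes_OO/\varpi^{p^k}$, we have
\[
H^i(\overline{N_n})=\varinjlim_k\ \fm\otimes_OH^i(N_n/\varpi^{p^k}).
\]
So $H^i(\overline{N_{n+2}})\to H^i(\overline{N_n})$ is zero for all $i$ and $n$, and therefore so is $H^i(\Phi(N_{n+4}))\to H^i(\Phi(N_n))$. Thus $\mu$ induces a map of towers $H^i(\Phi(-))$ with pro-zero kernel and cokernel, and Step One follows.

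\textbf{Step Two.} By Lemma \ref{retraction}, $1\otimes\rho$ is a retraction of $\iota$ as a map of towers of $\varphi$-complexes. Together with Step One, this shows that the bottom arrow in the commutative square
\[
\begin{array}{ccc}
\limone H^i(K_n^\varphi)&\longrightarrow&\limone H^i((K_n^*)^\varphi)\\[2pt]
\downarrow&&\downarrow\\[2pt]
\limone H^i(\Phi(K_n))&\longrightarrow&\limone H^i(\Phi(K_n^*))
\end{array}
\]
is injective. By exactness, $H^i((K_n^*)^\varphi)=H^i(K_n^\varphi)^*$, so the top arrow is zero by Lemma \ref{sum}. Hence the left arrow is zero.
\end{proof}

\section{Vanishing theorems}

\subsection{Finite local systems on smooth affinoids}

We need the following form of Artin vanishing over a valuation ring.

\begin{thm}[Hansen--Scholze]\label{HS}
Let $\mathcal{Y}$ be an affine scheme of finite presentation over $\cO_C$ whose fibers have dimension at most $d$. Let $\ell$ be a prime invertible in $\cO_C$, and let $\mathscr{G}$ be a constructible sheaf of $\bF_\ell$-modules on $\mathcal{Y}$. Then $H^i(\mathcal{Y},\mathscr{G})=0$ for $i>d$.
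\end{thm}

\begin{proof}
By \cite[Proposition 6.5]{HS}, pushforward along an affine map of finitely presented schemes over an absolutely integrally closed valuation ring is right t-exact for the relative perverse t-structure. Apply this to $\mathscr{G}[d]$ and $\mathcal{Y}\to\Spec\cO_C$. On the strictly local scheme $\Spec\cO_C$, the relative perverse t-structure is the standard one.
\end{proof}

\begin{prop}\label{smooth}
A finite locally constant sheaf $\sL$ on a smooth affinoid of dimension at most $d$ is $(d+\delta(\sL))$-Runge.
\end{prop}

\begin{proof}
Consider a smooth affinoid $V$ and $W=V(|h|\leq1)$. We may assume that $V$ is connected of dimension $d$, and that $\sL$ is killed by a prime $\ell$. By Theorem \ref{GZ}, $H^i(V,W;\sL)=0$ for $i>d+1$, and
\[
H^{d+1}(V,W;\sL)=\coker\bigl(H^d(V,\sL)\to H^d(W,\sL)\bigr).
\]
It remains to show that this cokernel vanishes when $\ell$ is either the characteristic of $C$ or invertible in $\cO_C$. The functor $H^{d+1}(V,W;-)$ is right exact on finite locally constant sheaves. Also, $\sL$ is a quotient of a finite sum of sheaves $\pi_*\bF_\ell$, with $\pi:V'\to V$ connected and finite \'etale. Replacing $V$ by $V'$, we may assume that $\sL=\bF_\ell$. (A similar reduction is used in \cite[\S3.2]{Han}.)

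Suppose first that $\ell=p$ is the characteristic of $C$. By the Artin--Schreier sequence, $H^i(W,\bF_p)=0$ for $i\geq2$, and $H^1(W,\bF_p)=\cO(W)/\{f^p-f\}$. The subgroup $\{f^p-f\}$ is open, since it contains all topologically nilpotent elements. As $\cO(V)$ has dense image in $\cO(W)$, restriction is surjective on $H^1$. This settles the case $d\geq1$, and if $d=0$ then $V$ is a point.

Now suppose that $\ell$ is invertible in $\cO_C$. By Elkik's theorem \cite[Th\'eor\`eme 7 and Remarque 2(c)]{Elk}, there are a smooth affine $C$-variety $Y$ and generators $b_1,\dots,b_r$ of the algebra $\cO(Y)$ such that $V$ is the subset of $Y^{\mathrm{an}}$ where all $|b_j|\leq1$. We may assume that $Y$ is connected, hence of dimension $d$. Perturbing $h$ by a function of norm less than one does not change $W$, so we may also assume that $h\in\cO(Y)$. Let $\mathcal{Y}$ be the spectrum of the subring
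\[
\cO_C[b_1,\dots,b_r,h]\subset\cO(Y).
\]
This scheme is flat and of finite type over $\cO_C$. It is therefore finitely presented, with fibers of dimension at most $d$. Its generic fiber is $Y$, while the rigid generic fiber of its formal completion is $W$.

Let $j:Y\to\mathcal{Y}$ and $i:\mathcal{Y}_s\to\mathcal{Y}$ be the inclusions of the two fibers. The comparison theorem for nearby cycles \cite[Theorem 3.5.13]{Hub} identifies $R\Gamma(\mathcal{Y}_s,i^*Rj_*\bF_\ell)$ with $R\Gamma(W,\bF_\ell)$, compatibly with pullback from $Y$. So the triangle $j_!\bF_\ell\to Rj_*\bF_\ell\to i_*i^*Rj_*\bF_\ell$ gives an exact sequence
\[
H^d(Y,\bF_\ell)\to H^d(W,\bF_\ell)\to H^{d+1}(\mathcal{Y},j_!\bF_\ell).
\]
The last group vanishes by Theorem \ref{HS}. The first map is thus surjective, and it factors through $H^d(V,\bF_\ell)$.
\end{proof}

\subsection{The reduction step}

\begin{thm}\label{runge}
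Every weakly Zariski-constructible torsion sheaf $\sF$ on an affinoid $X$ of dimension at most $d$ is $(d+\delta(\sF))$-Runge.
\end{thm}

\begin{proof}
Put $m=d+\delta(\sF)$.

\textbf{Step One.} \emph{The theorem holds if $X$ is smooth and $\sF$ is locally constant.}

By Lemma \ref{indfinite}, every point of $X^\Be$ has an affinoid neighborhood on which $\sF$ is a filtered union of finite locally constant sheaves. There $\sF$ is $m$-Runge, by Proposition \ref{smooth} and Lemma \ref{formal}. Now apply Theorem \ref{local}.

\textbf{Step Two.} \emph{Let $g\in\cO(X)$, and let $j:U\to X$ be the locus where $g\neq0$. If $U$ is smooth and $j^*\sF$ is locally constant, then $j_!j^*\sF$ is $m$-Runge.}

Scale $g$ so that $|g|\leq1$ on $X$. Let $V\subset X$ be an affinoid open and let $h\in\cO(V)$. For $N\geq1$ put
\[
\Omega_N=\{x\in V^\Be:|h^Ng(x)|>1\}.
\]
These open sets increase with $N$, and their union is the set where $|h|>1$ and $g\neq0$. By \eqref{compact},
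\[
H^i(V,V(|h|\leq1);j_!j^*\sF)=\varinjlim_NH^i_c(\Omega_N,\sF).
\]
The affinoid $V_N=V(|h^Ng|\geq1)$ is contained in $U$, and
\[
H^i_c(\Omega_N,\sF)=H^i(V_N,V_N(|h^Ng|\leq1);\sF).
\]
This group vanishes for $i>m$ by Step One.

\textbf{Step Three.} For the general case we use induction on $d$, starting from the empty space. We may assume that $X$ is reduced. The stratification of $X$ is finite, and $X$ is generically smooth because $C$ is algebraically closed. So each generic point of $\Spec\cO(X)$ has a Zariski neighborhood which is smooth and contained in a single stratum. By prime avoidance, there is a function $g$ as in Step Two whose zero locus $i:Z\to X$ has dimension less than $d$. In the exact sequence
\[
0\to j_!j^*\sF\to\sF\to i_*i^*\sF\to0,
\]
the first term is $m$-Runge by Step Two, and the last is $m$-Runge by induction and Lemma \ref{formal}. Hence so is $\sF$.
\end{proof}

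\begin{proof}[Proof of Theorem \ref{main}, apart from case ii]
Write $X=\bigcup U_n$ with $U_n$ a Weierstrass domain in $U_{n+1}$, and put $m=d+\delta(\sF)$. By Theorem \ref{runge} and Lemma \ref{formal}, we have $H^i(U_n,\sF)=0$ for $i>m$, and the tower $H^m(U_n,\sF)$ has surjective transition maps. By \eqref{milnor}, $H^i(X,\sF)=0$ for $i>m$. We always have $m\leq d+1$, and $m=d$ in case i.
\end{proof}

\subsection{Stein spaces and \texorpdfstring{$p$}{p}-torsion coefficients}

In this section and the next, $C$ has mixed characteristic $(0,p)$. We use the following case of the almost coherence of $p$-adic nearby cycles.

\begin{thm}[Zavyalov, {\cite[\S7.1]{Zav}}]\label{Zav}
Let $A_0$ be a flat $\cO_C$-algebra topologically of finite type, let $U$ be the generic fiber of $\mathrm{Spf}\,A_0$, and let $\sF$ be a Zariski-constructible sheaf of $\bF_p$-modules on $U$. Then each $H^i(U,\sF\otimes_{\bF_p}\cO^+/p)$ is an almost finitely generated $A_0/p$-module.
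\end{thm}

\begin{cor}\label{compactness}
If $U\Subset U'$ are affinoids and $\sF$ is a Zariski-constructible sheaf of $\bF_p$-modules on $U'$, then the image of
\[
H^i(U',\sF\otimes\cO^+/p)\to H^i(U,\sF\otimes\cO^+/p)
\]
is almost finitely generated over $\cO_C/p$.
\end{cor}

\begin{proof}
Choose a closed immersion $U'\to\bB^r$ as in the definition of $\Subset$, and let $A_0$ be the image of $\cO_C\langle T_1,\dots,T_r\rangle$ in $\cO(U')$. For large $N$, every $T_j^N$ lies in $p\cO^+(U)$. By Theorem \ref{Zav}, the image in question is almost finitely generated over $A_0/(p,T_1^N,\dots,T_r^N)$, and this ring is a finite $\cO_C/p$-module.
\end{proof}

\begin{proof}[Proof of Theorem \ref{limit}]
We use the notation of \S\ref{secfrob} with $E=C^\flat$, choosing $\varpi$ so that $O/\varpi=\cO_C/p$. The field $E$ is algebraically closed. To see that it is spherically complete, take a nested sequence of closed balls in $E$. By completeness we may assume that their radii have a positive limit. After discarding finitely many balls and applying an affine transformation, they all lie in $O$ and have radius greater than $|\varpi|$. Through $O/\varpi=\cO_C/p$ they then correspond to nested balls in $\cO_C$, so they have a common point.

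Let $\nu:X_{\proet}\to X_{\mathrm{\acute{e}t}}$ be the projection from Scholze's pro-\'etale site, and let $\widehat{\cO}^{\flat+}\subset\widehat{\cO}^\flat$ be the tilted structure sheaves. We recall some facts from \cite[\S\S3--5]{Sch}. Pullback along $\nu$ preserves cohomology, and pro-\'etale cohomology of an affinoid commutes with filtered colimits. The sheaf $\widehat{\cO}^{\flat+}$ is a perfect flat $O$-algebra whose reduction modulo $\varpi$ is $\nu^*(\cO^+/p)$. On both $\widehat{\cO}^{\flat+}$ and $\widehat{\cO}^\flat$, the map $\varphi-1$ is surjective with kernel $\bF_p$. Note also that $1-\varphi$ is bijective on $\fm\widehat{\cO}^{\flat+}$, since $\sum_{k\geq0}\varphi^k$ converges on its sections over any affinoid perfectoid.

The sheaf $\mathscr{M}=\nu^*\sF\otimes_{\bF_p}\widehat{\cO}^{\flat+}$ is a module over the twisted Laurent polynomial ring $O[\varphi^{\pm1}]$. Choose an injective resolution $\mathscr{I}^\bullet$ of it in the category of sheaves of such modules, and put $K_n=\Gamma(U_n,\mathscr{I}^\bullet)$. This is a tower of $\varphi$-complexes computing $R\Gamma(U_{n,\proet},\mathscr{M})$. Tensoring over $\bF_p$ is exact, so the facts just recalled give
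\[
K_n/\varpi\simeq R\Gamma(U_n,\sF\otimes\cO^+/p),\qquad
R\Gamma(U_n,\sF)\simeq K_n^\varphi\simeq(E\otimes_OK_n)^\varphi,\qquad
(\fm\otimes_OK_n)^\varphi\simeq0.
\]
By the first formula and Corollary \ref{compactness}, the tower satisfies the hypothesis of Proposition \ref{tower}. By the other two, $K_n^\varphi\to\Phi(K_n)$ is a quasi-isomorphism and both sides compute $R\Gamma(U_n,\sF)$. Proposition \ref{tower} therefore says that the identity map of $\limone H^i(U_n,\sF)$ is zero. The second assertion follows from \eqref{milnor}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}.ii]
The prime-to-$p$ part of $\sF$ is covered by case i. The $p$-primary part has a finite filtration by its multiples by powers of $p$, and the graded pieces are Zariski-constructible for the same stratification. So we may assume that $p\sF=0$. Write $X=\bigcup U_n$ with $U_n\Subset U_{n+1}$. By Theorem \ref{limit}, $H^i(X,\sF)=\varprojlim H^i(U_n,\sF)$, and this vanishes for $i>d$ by Theorem \ref{GZ}.
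\end{proof}

\subsection{Counterexamples}

All three parts of Theorem \ref{sharp} come from a single tower. Fix a real number $\sigma>0$, and a strictly increasing sequence $r_n\in|C^\times|$ with limit $1/\sigma$ and with $r_1>|p|/\sigma$. Put
\[
I_n=\{a\in C:|a|<1/r_n\},\qquad J=\{a\in C:|a|\leq\sigma\},\qquad Q_n=I_n/J.
\]
Our choice of $r_1$ ensures that $pI_n\subset J$.

\begin{lem}\label{badtower}
We have $\limone Q_n^{(\bN)}\neq0$. If $C$ contains a nested sequence of closed balls with empty intersection whose radii tend to $\sigma$, then also $\limone Q_n\neq0$.
\end{lem}

\begin{proof}
Constant towers have no $\limone$. For any set $P$ we therefore have
\[
\limone Q_n^{(P)}=\limone I_n^{(P)}=\coker\Bigl(C^{(P)}\to\varprojlim\,(C/I_n)^{(P)}\Bigr).
\]
For $P=\bN$, take $a_k\in C$ with $|a_k|$ strictly decreasing to $\sigma$. Modulo each $I_n$, only finitely many $a_k$ are nonzero, so $(a_k)$ defines an element of the inverse limit. It does not come from $C^{(\bN)}$, because no $a_k$ lies in $\bigcap I_n=J$. For $P$ a point, the given balls determine an element of $\varprojlim C/I_n$. Their radii all exceed $\sigma$, so a preimage in $C$ would lie in every one of them.
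\end{proof}

Below we use that $\limone$ is right exact. We also use that an overconvergent torsion sheaf on a disc or an annulus, open or not, has no cohomology above degree two \cite[Theorem 4.2.6]{Ber}. We identify $\bF_p$ with $\mu_p$.

\begin{proof}[Proof of Theorem \ref{sharp}]
Let $D$ be the open disc of radius $1/\sigma$, and let $D_n\subset D$ be the closed disc of radius $r_n$. By Kummer theory, $H^1(D_n,\mu_p)=\cO(D_n)^\times/p$. The homomorphism $u\mapsto u'(0)/u(0)$ maps $\cO(D_n)^\times$ onto $I_n$. It induces a surjection of towers $H^1(D_n,\mu_p)\to Q_n$.

Taking $\sigma=1$ and forming countable direct sums, we deduce part ii from Lemma \ref{badtower} and \eqref{milnor}.

For part i, choose nested closed balls in $C$ with empty intersection. Their radii tend to some $\sigma>0$, since $C$ is complete. The same argument now gives $H^2(D,\bF_p)\neq0$. The space $X=D\times(\mathbf{G}_m^{\mathrm{an}})^{d-1}$ is smooth and Stein; let $\pi:X\to D$ be the projection. Higher direct images of $\bF_p$ along maps of algebraic varieties commute with analytification in characteristic zero \cite[Theorem 3.8.1]{Hub}. Hence $R^{d-1}\pi_*\bF_p\cong\bF_p$, and $R^q\pi_*\bF_p=0$ for $q\geq d$. The Leray spectral sequence gives $H^{d+1}(X,\bF_p)\cong H^2(D,\bF_p)\neq0$.

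For part iii, take $\sigma=1$, and write $X=Y\times\bB^1$ with $Y=\{|p|\leq|S|<1\}$. The annuli $Y_n=\{|p|\leq|S|\leq r_n\}$ exhibit $Y$, and hence $X$, as a quasi-Stein space. Let $\pi:X\to Y$ be the projection. The sheaves $R^q\pi_*\mu_p$ are overconvergent, and their stalks are the cohomology groups of closed discs over algebraically closed fields \cite[Theorem 5.3.1]{Ber}. They vanish for $q\geq2$, so
\[
H^3(X,\mu_p)=H^2(Y,R^1\pi_*\mu_p).
\]
The Kummer map $(\pi_*\cO^\times)/p\to R^1\pi_*\mu_p$ is injective. It is also surjective on stalks. Indeed, over an algebraically closed nonarchimedean field $C'\supset C$, the $p$th powers are open in $C'\langle T\rangle^\times$. So every class is represented by a polynomial with coefficients in any given dense subfield of $C'$, and such a representative extends to an \'etale neighborhood.

Let $\cO^{\circ\circ}$ be the sheaf of topologically nilpotent functions on $Y$, and consider the overconvergent sheaf
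\[
\sQ=\cO^{\circ\circ}/p\cO^{\circ\circ}=\fm_C\otimes_{\cO_C}\cO^+/p.
\]
Let $P$ be the set of primes different from $p$. If $V$ is an affinoid \'etale over $Y$ and $u\in\cO(V)\langle T\rangle^\times$, then $Tu'/u=\sum b_kT^k$ with $b_k\in\cO^{\circ\circ}(V)$ tending to zero. Sending $u$ to $(b_q)_{q\in P}$ defines a map $R^1\pi_*\mu_p\to\sQ^{(P)}$. For $a\in\cO^{\circ\circ}(V)$, the unit $1+aT^q$ goes to the element with $qa$ in position $q$ and zero elsewhere. So this map is surjective, and $H^3(X,\mu_p)$ surjects onto $H^2(Y,\sQ^{(P)})$.

By \eqref{milnor} and Lemma \ref{badtower}, it now suffices to find a surjection of towers $H^1(Y_n,\sQ)\to Q_n$. Adjoining all $p$-power roots of $S$ gives an affinoid perfectoid $\bZ_p(1)$-cover of $Y_n$. Its ring of functions $R_n$ consists of the convergent series $\sum_{a\in\bZ[1/p]}c_aS^a$. On this cover $\cO^+/p$ is almost acyclic \cite[Lemma 4.10]{Sch}, and tensoring with $\fm_C$ turns almost isomorphisms into isomorphisms. Fixing a generator $\gamma$ of $\bZ_p(1)$, we obtain
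\[
H^1(Y_n,\sQ)=R_n^{\circ\circ}/\bigl(pR_n^{\circ\circ}+(\gamma-1)R_n^{\circ\circ}\bigr).
\]
The coefficient $c_1$ is $\gamma$-invariant and maps $R_n^{\circ\circ}$ onto $I_n$, compatibly in $n$. This gives the required surjection.
\end{proof}

\subsection{Covering spaces and \texorpdfstring{$\ell$}{l}-adic local systems}

Proposition \ref{caps} involves no sheaf, so it applies to other cohomology theories. We close with two examples, over an arbitrary $C$. Following de Jong \cite{dJ}, a \emph{covering space} of an affinoid $X$ is a map which becomes a disjoint union of finite \'etale maps over a neighborhood of each point of $X^\Be$. Likewise, a \emph{$\bQ_\ell$-local system} is required to have a $\bZ_\ell$-lattice near each point of $X^\Be$, but need not have one globally.

\begin{cor}
Let $X$ be an affinoid of dimension $d$.

\emph{i.} If $\pi:Y\to X$ is a covering space and $\sF$ is a weakly Zariski-constructible torsion sheaf on $Y$, then $H^i(Y,\sF)=0$ for $i>d+\delta(\sF)$.

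\emph{ii.} If $\ell$ is invertible in $\cO_C$ and $\mathbf{L}$ is a $\bQ_\ell$-local system on $X$, then $H^i(X_{\proet},\mathbf{L})=0$ for $i>d$.
\end{cor}

\begin{proof}
Proposition \ref{caps} gives a finite chain from $X$ to the empty domain whose caps lie in neighborhoods as above. By excision, it suffices to bound the relative cohomology for a pair $(V,W)$, where $V$ is a cap and $W=V(|u|\leq1)$.

In case i, $\pi^{-1}(V)$ is a disjoint union of affinoids. So $H^i(\pi^{-1}(V),\pi^{-1}(W);\sF)$ is a product of groups which vanish for $i>d+\delta(\sF)$ by Theorem \ref{runge}.

In case ii, choose a lattice $\mathbf{L}^\circ$ over $V$. The relative cohomology is computed by
\[
\bigl(R\varprojlim_k R\Gamma(V,W;\mathbf{L}^\circ/\ell^k)\bigr)[1/\ell].
\]
By Theorem \ref{runge}, the terms of this tower have no cohomology above degree $d$, and the transition maps are surjective in degree $d$. So the limit has no cohomology above degree $d$ either.
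\end{proof}

\end{document}
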